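\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rz}{\mathcal{R}}
\newcommand{\Hp}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}^w}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\dv}{div}
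\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The Fefferman--Stein theorem for degenerate elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the Hardy space of a degenerate elliptic operator with real measurable coefficients by the integrability of its Riesz transform. Let $L_w=-w^{-1}\dv(wA\nabla)$, where $w\in A_2$ and $A$ is real, bounded and uniformly elliptic, with no smoothness or symmetry. We prove that the $L^1(w)$-norm of the conical square function of $f$ is comparable to $\|f\|_{L^1(w)}+\|\nabla L_w^{-1/2}f\|_{L^1(w)}$, and we obtain the corresponding description of $\Hp^p(w)$ for $p$ slightly below $1$. For the Laplacian this is the theorem of Stein--Weiss and Fefferman--Stein, which rests on the subharmonicity of a power of a harmonic gradient. We replace subharmonicity by a mean value inequality for solutions that increase in the transversal direction. As consequences we obtain an F.~and M.~Riesz theorem for $\partial_t^2-L_w$ and a Fefferman--Stein decomposition of BMO. The results appear to be new even when $w\equiv1$.
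\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The solution of the Kato conjecture in \cite{AHLMT} made it possible to study the Riesz transform and the square functions of a divergence form operator whose coefficients are merely bounded and measurable. The $L^p$ theory is presented in \cite{Au}. The theory for $p\le1$, in which Hardy spaces are defined through conical square functions, was built in \cite{HM,HMM}; see \cite{AT} for earlier results under Gaussian bounds.

A parallel theory exists when the ellipticity degenerates like an $A_2$ weight. Local regularity goes back to E.~Fabes, C.~Kenig and R.~Serapioni \cite{FKS}. The Kato estimate was proved by D.~Cruz-Uribe and C.~Rios \cite{CR}, and the $L^p(w)$ theory is in \cite{CMR}. L.~Chen, J.M.~Martell and C.~Prisuelos-Arribas \cite{CMP} obtained weighted estimates for the conical square functions, with Hardy spaces and boundary value problems as the intended applications. Anisotropic and parabolic extensions can be found in \cite{BR1,BR2,Ba2}.

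One basic classical theorem has had no counterpart in either theory. By the work of E.M.~Stein and G.~Weiss \cite{SW} and of C.~Fefferman and E.M.~Stein \cite{FS}, a function belongs to $H^1(\R^n)$ as soon as it and its Riesz transforms are \emph{integrable}. The Riesz transform characterizations known for rough operators when $p\le1$ (see \cite{HMM}, and \cite{YZ} in the degenerate case) measure $\nabla L^{-1/2}f$ in a Hardy space norm. They therefore assume the cancellation that the classical theorem produces. The $L^1$ statement is known in settings with more structure, such as Bessel operators \cite{MS}, homogeneous groups \cite{CG}, and Schr\"odinger operators $-\Delta+V$ \cite{DZ}. The proofs go back either to the subharmonicity of $|\nabla u|^q$ for some $q<1$, or to the construction of A.~Uchiyama \cite{Uc}, which uses a convolution structure. Neither tool is available for measurable coefficients: the equation cannot be differentiated, and gradients of solutions need not be locally bounded.

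Here we prove the theorem for all real coefficients and all $A_2$ weights. To state a sample of the results, let $w\in A_2$ and let $A$ be a real measurable $n\times n$ matrix such that
\begin{equation}\label{ell}
A(x)\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2,\qquad |A(x)\xi|\le\Lambda|\xi|,\qquad \xi\in\R^n,\ \text{a.e. }x\in\R^n .
\end{equation}
Set $L_w=-w^{-1}\dv(wA\nabla)$ and, as in \cite{CMP},
\[
\St_{\rm H}^{L_w}f(x)=\Big(\iint_{|x-y|<t}|t^2L_we^{-t^2L_w}f(y)|^2\frac{dw(y)\,dt}{t\,w(B(y,t))}\Big)^{\frac12}.
\]

\begin{theorem}\label{thm:intro}
Let $A$ be a real matrix satisfying \eqref{ell}.
\begin{enumerate}
\item[$(a)$] If $w\in A_2$ and $f\in L^2(w)$, then
\[
\|\St_{\rm H}^{L_w}f\|_{L^1(w)}\approx\|f\|_{L^1(w)}+\|\nabla L_w^{-1/2}f\|_{L^1(w)} .
\]
\item[$(b)$] If $L=-\dv(A\nabla)$, then $f\in L^1(\R^n)$ belongs to $H^1(\R^n)$ if and only if $\nabla L^{-1/2}f$ is integrable.
\end{enumerate}
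\end{theorem}

The new part is the control of the Hardy space norm by the two $L^1$ norms. To our knowledge it was not known even for $w\equiv1$ and symmetric $A$, nor for $A=I$ and general $w$.

The proof has three ingredients. First, at most locations and scales the operator is weakly close to one with constant coefficients, and the error satisfies a Carleson condition. This uses monotone matrices of the kind employed in homogenization \cite{DM,AKM}. For the weight alone it reduces to the Carleson condition for $A_\infty$ weights in \cite{FKP}. Second, if $\partial_tu>0$, this approximation allows us to carry out the Stein--Weiss computation on a smoothed copy of $u$, with integrations by parts in the style of \cite{KP}. The outcome is a mean value inequality for non-negative $f$. Third, changes of sign of $f$ are paid for by the convexity of the $L^1$ norm. This last step is inspired by the martingale theorem of S.~Janson \cite{Ja}.

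The paper is organized as follows. Section \ref{sec:pre} collects notation and known facts, and Section \ref{sec:main} states the main results. Section \ref{sec:aux} contains estimates for the Riesz transform and the three ingredients just described. The main results are proved in Section \ref{sec:proofs}. In Section \ref{sec:cons} we deduce Theorem \ref{thm:intro} and the decomposition of BMO. The appendix contains an elementary convexity lemma.

\section{Preliminaries}\label{sec:pre}

Throughout, $n\ge2$ and functions are real valued; the complex case follows by taking real and imaginary parts. Unless we say otherwise, constants depend only on $n$, $\Lambda$ and $[w]_{A_2}$. We write $\|\cdot\|_p$ for the norm of $L^p(w)$, and $\fint_EF\,dw=w(E)^{-1}\int_EF\,dw$.

\subsection{Weights}
We also regard $w$ as an $A_2$ weight on $\R^{n+1}$ that does not depend on the extra variable. There is $\epsilon>0$ such that, for every ball $B$ and measurable $E\subset B$,
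\begin{equation}\label{A2}
\Big(\frac{|E|}{|B|}\Big)^2\lesssim\frac{w(E)}{w(B)}\lesssim\Big(\frac{|E|}{|B|}\Big)^{\epsilon},
\qquad
\fint_B|F|\,dx\lesssim\Big(\fint_B|F|^2dw\Big)^{\frac12}.
\end{equation}
The same holds for $w^{-1}$. The Hardy--Littlewood maximal operator for the measure $dw$ is denoted by $\M$.

A bounded family $(a_Q)$ indexed by the dyadic cubes of $\R^n$ is \emph{Carleson} if $\sum_{Q\subset Q_0}a_Q^2\,w(Q)\lesssim w(Q_0)$ for all dyadic $Q_0$. It suffices to check this with Lebesgue measure in place of $w$. Indeed, in that case the John--Nirenberg lemma bounds every $L^s(dx)$-average of $\sum_{Q\subset Q_0}a_Q^2\one_Q$ over $Q_0$, and $w$ satisfies a reverse H\"older inequality.

\subsection{Degenerate elliptic operators}
We write $L=L_w$. Points of $\R^{n+1}$ are $X=(x,t)$. The variable $t$ is given the index $0$, and $e_0$ is the corresponding unit vector. Put $\bA(X)=w(x)\diag(1,A(x))$. A \emph{solution} in an open subset of $\R^{n+1}$ is a function $u\in W^{1,2}_{\rm loc}(w)$ with $\dv(\bA\nabla u)=0$, that is, $\partial_t^2u=Lu$. Then $\partial_tu$ is also a solution. Solutions satisfy the Caccioppoli, local boundedness and Harnack inequalities, and they are H\"older continuous with some exponent $\alpha\in(0,1)$ \cite{FKS,HKM}. The Caccioppoli and Sobolev--Poincar\'e inequalities give a reverse H\"older inequality for $\nabla u$, which self-improves to
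\begin{equation}\label{RH}
\sigma_u(X):=\Big(\fint_{B(X,t/2)}|\nabla u|^2dw\Big)^{\frac12}\lesssim_s\Big(\fint_{B(X,3t/4)}|\nabla u|^sdw\Big)^{\frac1s},\qquad s>0 .
\end{equation}

By \cite{CR}, $\sqrt L$ has domain $W^{1,2}(w)$ and $\|\sqrt Lg\|_2\approx\|\nabla g\|_2$. Hence the Riesz transform $\Rz=\nabla L^{-1/2}$ is bounded on $L^2(w)$.

Let $k_s(x,y)$ be the kernel of $e^{-s^2L}$ with respect to $dw$. Since $A$ is real, the parabolic Harnack inequality holds \cite{Is}. Consequently (see \cite{AN,Ba1}), $k_s$ has integral $1$ in each variable and, after decreasing $\alpha$ if necessary,
\begin{gather}
\frac{e^{-C|x-y|^2/s^2}}{w(B(x,s))}\lesssim k_s(x,y)\lesssim\frac{e^{-c|x-y|^2/s^2}}{w(B(x,s))},\label{G1}\\
|k_s(x,y)-k_s(x,y')|\lesssim\Big(\frac{|y-y'|}s\Big)^\alpha\,\frac{e^{-c|x-y|^2/s^2}+e^{-c|x-y'|^2/s^2}}{w(B(x,s))}.\label{G2}
\end{gather}
By analyticity, the kernel of $s^2Le^{-s^2L}$ satisfies the same upper bounds. By subordination, the kernel of $P_t=e^{-t\sqrt L}$ satisfies
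\begin{equation}\label{Poisson}
p_t(x,y)\approx\frac{t}{t+|x-y|}\,\frac1{w(B(x,t+|x-y|))}.
\end{equation}
We fix $q\in(0,1)$ once and for all by $1/q=1+\alpha/(4n)$.

\subsection{Hardy spaces}
A function $\psi$ is \emph{admissible} for an open ball $B$ of radius $r$ if $\supp\psi\subset\overline B$ and $\|\psi\|_\infty+r^\alpha[\psi]_{C^\alpha}\le1$. For $f\in L^1(w)$ put
\[
m_B(f)=\sup_{\psi\text{ admissible}}\Big|\fint_Bf\psi\,dw\Big|,\qquad
f^\star(x)=\sup_{B\ni x}m_B(f),\qquad \|f\|_{\Hp^p(w)}=\|f^\star\|_p .
\]
The function $f^\star$ is lower semicontinuous, and $|f|\lesssim f^\star\le\M f$ almost everywhere. Splitting $k_s(x,\cdot)$ into pieces supported in dyadic annuli gives $|e^{-s^2L}f|\lesssim f^\star$, and hence $|P_tf|\lesssim f^\star$.

For $p\le1$ close to $1$, the quasi-norm $\|f^\star\|_p$ is equivalent to that of the Coifman--Weiss Hardy space of $(\R^n,|\cdot|,dw)$, whose atoms satisfy $\int a\,dw=0$ \cite{CW,GLY}. When $w\equiv1$ this is the usual Hardy space.

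\subsection{Hat functions}
A \emph{node} in $\R^m$ is a pair $T=(z_T,\ell_T)$, with \emph{step} $\ell_T\in2^{\mathbb Z}$ and center $z_T\in\ell_T\mathbb Z^m$. Let
\[
\phi_T(x)=\prod_{i=1}^m\big(1-|x_i-(z_T)_i|/\ell_T\big)_+,
\]
and let $Q_T$ be the open cube $\{\phi_T>0\}$. The functions $\phi_T$ with a given step form a partition of unity. A linear combination $\phi$ of them is a \emph{spline} of that step, and its coefficients are the values $\phi(z_T)$. It is also a spline of every smaller step.

The \emph{descendants} of $T$ after $k$ generations are the nodes of step $2^{-k}\ell_T$ centered in $Q_T$. When $k=1$ they are the \emph{children} of $T$, and $T$ is one of their \emph{parents}. A child $T'$ satisfies $Q_{T'}\subset Q_T$ and $2Q_{T'}\subset2Q_T$, and
\[
\phi_T=\sum_{T'\text{ child of }T}\phi_T(z_{T'})\,\phi_{T'} .
\]
When speaking of Carleson families we identify a node of $\R^n$ with the dyadic cube $z_T+[0,\ell_T)^n$.

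\section{Main results}\label{sec:main}

From now on $w\in A_2$, and $A$ is real and satisfies \eqref{ell}. By Lemma \ref{lem:R} below, $\Rz$ extends to a bounded operator from $L^1(w)$ to $L^{1,\infty}(w)$. Thus $\Rz f$ is defined almost everywhere for every $f\in L^1(w)$.

\begin{theorem}\label{thm:main}
There is $p_0=p_0(n,\Lambda,[w]_{A_2})<1$ such that, for $p_0<p\le1$ and all $f\in L^1(w)$,
\[
\|f\|_{\Hp^p(w)}\approx\|f\|_{L^p(w)}+\|\nabla L_w^{-1/2}f\|_{L^p(w)} .
\]
In particular, one side is finite if and only if the other is.
\end{theorem}

The second result is an F.~and M.~Riesz theorem. Its hypothesis allows a priori the boundary trace of $\partial_tu$ to be a singular measure, and its conclusion rules this out.

\begin{theorem}\label{thm:FM}
Let $u$ be a solution in $\R^{n+1}_+$ such that $N_0=\sup_{t>0}\|\nabla_{x,t}u(\cdot,t)\|_{L^1(w)}<\infty$. Then there is $f\in L^1(w)$ with $\|f\|_{\Hp^1(w)}\lesssim N_0$ such that $\partial_tu=P_tf$ and $\nabla_xu=-\Rz P_tf$.
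\end{theorem}

Both theorems will be deduced from the following substitute for subharmonicity. Its point is that the exponent $q$ on the right is smaller than $1$.

\begin{theorem}\label{thm:mean}
There is $C_0=C_0(n)$ with the following property. If $B\subset\R^n$ is a ball, $0\le f\in L^2(w)$, and $h\in W^{1,2}(C_0B,w)$ satisfies $Lh=0$ in $C_0B$, then
\[
\fint_Bf\,dw\lesssim\Big(\fint_{C_0B}\big(f+|\Rz f+\nabla h|\big)^qdw\Big)^{\frac1q}.
\]
\end{theorem}

\section{Auxiliary results}\label{sec:aux}

\subsection{Estimates for the Riesz transform}
The estimates of this subsection are standard consequences of the kernel bounds.

\begin{lemma}\label{lem:R}
\begin{enumerate}
\item[$(a)$] $\Rz$ is of weak type $(1,1)$ with respect to $dw$. If $q\le p\le1$ and $a$ is supported in a ball $B$ with $\int a\,dw=0$, then $\|\Rz a\|_p^p\lesssim\|a\|_\infty^p\,w(B)$.
\item[$(b)$] Let $B$ have radius $r$, let $M\ge4$, and let $\one_{MB}\le\phi\le1$ with $|\nabla\phi|\lesssim(Mr)^{-1}$. Suppose that $f\in L^1(w)$ and $m_{sB}(f)\le\lambda$ for all $s\ge2$. Then $\Rz((1-\phi)f)=\nabla h+e$ on $B$, where $Lh=0$ in $B$ and $(\fint_B|e|^2dw)^{1/2}\lesssim\lambda/M$.
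\item[$(c)$] Let $f\ge0$ be Lipschitz with compact support. If $B=B(x,t)$ and $t/4\le s\le2t$, then $(\fint_B|\Rz(f-P_sf)|^qdw)^{1/q}\lesssim P_tf(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Rz f=c\int_0^\infty\nabla e^{-s^2L}f\,ds$. Let $B$ have radius $\rho$, and let $B'$ be the concentric ball of radius $\rho'=\max\{\rho,s\}$. Suppose that $f$ vanishes on $4B$, and put $k=e^{-s^2L}f$. Caccioppoli's inequality and \eqref{G1} give
\[
\|\nabla k\|_{L^2(B,w)}\lesssim\frac1{\rho'}\|k\|_{L^2(2B',w)}+\rho'\|Lk\|_{L^2(2B',w)}
\lesssim\frac{\min\{1,s/\rho\}^2}{s\,w(B')^{1/2}}\|f\|_1 .
\]
If also $\int f\,dw=0$ and $f$ is supported in a ball of radius $r$, then \eqref{G2} gives an extra factor $(r/s)^\alpha$. Integrating in $s$ and using \eqref{A2}, we obtain in the two cases
\begin{equation}\label{off}
\Big(\fint_B|\Rz f|^2dw\Big)^{\frac12}\lesssim\frac{\|f\|_1}{w(B)},
\qquad
\Big(\fint_B|\Rz f|^2dw\Big)^{\frac12}\lesssim\Big(\frac r\rho\Big)^\alpha\frac{\|f\|_1}{w(B)} .
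\end{equation}
The second bound, the $L^2(w)$ bound and the Calder\'on--Zygmund decomposition give the weak type $(1,1)$ estimate. By density, the formula for $\Rz f$ on $B$ and \eqref{off} hold for all such $f\in L^1(w)$. Summing \eqref{off} over dyadic annuli gives the rest of $(a)$, because $2n(1-p)<\alpha p$.

For $(b)$, put $f_1=(1-\phi)f$. By the above, $\Rz f_1=\nabla g$ on $B$ for some $g\in W^{1,2}(B,w)$, and $Lg=c\int_0^\infty Le^{-s^2L}f_1\,ds$. For $x\in B$, split the product of $1-\phi$ and the kernel of $s^2Le^{-s^2L}$ at $x$ into pieces supported where $|y-x|\approx\rho=2^jMr$, $j\ge0$. Each piece is a multiple of an admissible function. Thus
\[
|s^2Le^{-s^2L}f_1(x)|\lesssim\lambda\sum_{\rho}\frac{w(B(x,\rho))}{w(B(x,s))}\Big(1+\frac\rho s\Big)e^{-c\rho^2/s^2}\lesssim\lambda\min\Big\{1,\frac s{Mr}\Big\}^2 .
\]
Therefore $|Lg|\lesssim\lambda/(Mr)$ on $B$. Let $h$ solve $Lh=0$ in $B$ with the boundary values of $g$. The energy estimate and Poincar\'e's inequality give the bound for $e=\nabla(g-h)$.

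For $(c)$, write $f=f_1+f_2$, where both terms are non-negative and Lipschitz, $\supp f_1\subset4B$, and $f_2=0$ on $3B$. By \eqref{Poisson}, $\|f_1\|_1\lesssim w(B)P_tf(x)$. So $(a)$ and Kolmogorov's inequality take care of $f_1$. The solution $v_2(\cdot,\tau)=P_\tau f_2$ vanishes on $3B\times\{0\}$. By \eqref{Poisson} it is at most $CP_tf(x)$ on $2B\times(0,4t)$. Since $\Rz(f_2-P_sf_2)=\int_0^s\nabla_xv_2\,d\tau$, the Cauchy--Schwarz inequality and Caccioppoli's inequality at the boundary finish the proof.
\end{proof}

\subsection{Carleson measure condition}
For a dyadic cube $Q\subset\R^n$ set $W_Q=Q\times(\ell(Q)/2,\ell(Q)]$. The next result says that the flux of every solution is weakly close to a smooth matrix times its gradient.

\begin{proposition}\label{prop:hom}
There are a Carleson family $(\gamma_Q)$ and a smooth matrix field $\bB=b\diag(1,\bar A)$ on $\R^{n+1}_+$, with $\bar A$ real, bounded and uniformly elliptic, such that the following hold for $X=(x,t)\in W_Q$.
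\begin{enumerate}
\item[$(a)$] $b(X)\approx w(Q)/|Q|$, and $t^k|\nabla^k\bB|\lesssim_k\gamma_Q\,b(X)$ on $B(X,t/2)$ for all $k\ge1$.
\item[$(b)$] If $u$ is a solution in $B(X,t/2)$ and $\psi\in C^1_c(B(X,t/4))$, then
\[
\Big|\int\psi(Y)\,\big(\bA(Y)-\bB(X)\big)\nabla u(Y)\,dY\Big|\lesssim\gamma_Q\,b(X)\,t^{n+2}\,\|\nabla\psi\|_\infty\,\sigma_u(X).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We work with nodes in $\R^d$, $d=n+1$, and put $\av F_T=\int F\phi_T\,dX/\int\phi_T\,dX$. Then $\av F_T=\sum\theta_{T'}\av F_{T'}$, where the sum runs over the children of $T$ and $\theta_{T'}=2^{-d}\phi_T(z_{T'})$. These weights are at least $4^{-d}$ and add up to $1$. The matrices and numbers attached to $T$ below do not depend on the $t$-coordinate of $z_T$. So they may also be indexed by nodes of $\R^n$.

\smallskip
\emph{Step 1: monotone matrices.}
Consider the Hilbert space of gradients of solutions in $Q_T$, with norm $\|\nabla u\|_T=\av{w|\nabla u|^2}_T^{1/2}$. On it define
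\[
\Pi_T\nabla u=\big(\av{\nabla u}_T,\av{\bA\nabla u}_T\big)\in\R^{2d}.
\]
For $E\in\R^{2d}$ let $r_T^E=\Pi_T^*E$. Put $\bN_T=\Pi_T\Pi_T^*$, so that $E\cdot\bN_TE=\|r_T^E\|_T^2$. By the Cauchy--Schwarz inequality,
\[
0\le\bN_T\le C_1\bD_T,\qquad\text{where }\bD_T=\diag\big(\av{w^{-1}}_TI,\av w_TI\big).
\]
Restrictions of solutions are solutions, and $\Pi_T=\sum\theta_{T'}\Pi_{T'}$. Expanding the squares, we get
\begin{equation}\label{pyth}
\sum\theta_{T'}\|r_T^E-r_{T'}^E\|_{T'}^2=E\cdot\Delta_TE,\qquad\Delta_T:=\sum\theta_{T'}\bN_{T'}-\bN_T .
\end{equation}
In particular $\Delta_T\ge0$. Write $[\mathbf M]=|\bD_T^{-1/2}\mathbf M\,\bD_T^{-1/2}|$ and define
\[
\alpha_T^2=[\Delta_T]+\max_{T'\text{ child}}\big([\bN_{T'}-\bN_T]^2+[\bD_{T'}-\bD_T]^2\big)\lesssim1 .
\]

The matrix $\bG_T=2C_1\bD_T-\bN_T$ is comparable to $\bD_T$. Moreover $\sum\theta_{T'}\bG_{T'}=\bG_T-\Delta_T$ and $\sum\theta_{T'}\bD_{T'}=\bD_T$. The function $\log\det$ is uniformly concave on compact convex sets of positive matrices, and its differential at $\bG$ is $\tr(\bG^{-1}\cdot)$. Hence $\Theta_T=\log\det\bG_T+\log\det\bD_T$ satisfies
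\[
c\,\alpha_T^2\le\Theta_T-\sum\theta_{T'}\Theta_{T'} .
\]
Since $w\in A_2$, the numbers $\Theta_T$ are bounded. Iterating from a node $T_0$ gives
\[
\sum_{\ell_T\le\ell_{T_0}}\phi_{T_0}(z_T)\,\ell_T^d\,\alpha_T^2\lesssim\ell_{T_0}^d .
\]
By independence of $t$, the family $(\alpha_T)$ is Carleson.

Let $k_0\ge3$ be a large integer, to be fixed. Let $\alpha_T^*$ be the maximum of $\alpha_{T'}$ over $T$ and its descendants after at most $k_0$ generations. This family is Carleson too. By dilating and multiplying $w$ by a constant, we may normalize a given node so that $\ell_T=\av w_T=1$. Then \eqref{pyth} shows that, for those descendants,
\begin{equation}\label{close}
|\bN_{T'}-\bN_T|\le C_{k_0}\alpha_T^*,\qquad\|r_{T'}^E-r_T^E\|_{T'}\le C_{k_0}\alpha_T^*|E| .
\end{equation}

\smallskip
\emph{Step 2: non-degeneracy.}
Normalize $T$. For a unit vector $e\in\R^d$ let $u_e$ be the solution in $Q_T$ with boundary values $e\cdot X$. Its energy is bounded, and
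\begin{equation}\label{Dir}
\fint_{Q_T}\nabla u_e\,dX=e,\qquad e\cdot\fint_{Q_T}\bA\nabla u_e\,dX=\fint_{Q_T}\bA\nabla u_e\cdot\nabla u_e\,dX\ge c .
\end{equation}
The hat functions of the descendants after $k_0$ generations add up to $1$ on $Q_T$, except in a boundary layer of width $2^{-k_0}$. We estimate the layer by \eqref{A2}. On each descendant we use $|E\cdot\Pi_{T'}\nabla u_e|\le\|r_{T'}^E\|_{T'}\|\nabla u_e\|_{T'}$ and \eqref{close}. This gives
\begin{equation}\label{span}
\Big|E\cdot\fint_{Q_T}(\nabla u_e,\bA\nabla u_e)\,dX\Big|\le C\|r_T^E\|_T+\big(C2^{-\epsilon k_0/2}+C_{k_0}\sqrt{\alpha_T^*}\big)|E| ,
\end{equation}
with $C$ independent of $k_0$. Call $T$ \emph{good} if $\alpha_T^*\le\epsilon_0$, where $C_{k_0}\sqrt{\epsilon_0}\le2^{-\epsilon k_0/2}$.

Write $\bN_T=(\bN_T^{ij})_{i,j=1,2}$ in $d\times d$ blocks. For good $T$ and large $k_0$, the choice $E=(e,0)$ in \eqref{span} shows that $\bN_T^{11}\ge cI$, with $c$ independent of $k_0$. We define $\widetilde\bB_T=\bN_T^{21}(\bN_T^{11})^{-1}$ if $T$ is good, and $\widetilde\bB_T=\av w_TI$ otherwise. Then $|\widetilde\bB_T|\lesssim\av w_T$. Let $\beta_T\lesssim1$ be the best constant in
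\begin{equation}\label{beta}
\big|\av{\bA\nabla u}_T-\widetilde\bB_T\av{\nabla u}_T\big|\le\beta_T\av w_T^{1/2}\|\nabla u\|_T ,
\end{equation}
for solutions $u$ in $Q_T$. Put $E_T(e)=(-\widetilde\bB_T^{\,\top}e,e)$. Then $\beta_T\av w_T^{1/2}=\sup_{|e|=1}\|r_T^{E_T(e)}\|_T$. If $T$ is good, the first $d$ components of $\bN_TE_T(e)$ vanish.

\smallskip
\emph{Step 3: the family $(\beta_T)$ is Carleson.}
Let $\widehat T$ be a node of step $8\ell_T$ whose center is nearest to $z_T$, and normalize $\widehat T$. Then $\phi_{\widehat T}\gtrsim1$ on $3Q_T$. Let $u$ be a solution in $Q_{\widehat T}$, and let $\rho_s$ be a mollifier of small radius $s$. Since $w\in A_2$, we have $\|u-\rho_s*u\|_{L^2(2Q_T,w)}\lesssim s\|\nabla u\|_{\widehat T}$. Replacing $\rho_s(X-\cdot)$ by its spline interpolant of step $2^{-k_0}$, we also find on $2Q_T$ that
\[
|\nabla\rho_s*u|\le C_s\Big(2^{-k_0}\|\nabla u\|_{\widehat T}+\max_{T'}|\av{\nabla u}_{T'}|\Big).
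\]
Here $T'$ runs over the descendants of $\widehat T$ after $k_0$ generations. By Caccioppoli's inequality,
\[
\|\nabla u\|_T\le\big(Cs+C_s2^{-k_0}\big)\|\nabla u\|_{\widehat T}+C_s\max_{T'}|\av{\nabla u}_{T'}| .
\]

Suppose that $T$ and $\widehat T$ are good, and apply this to $\nabla u=r_{\widehat T}^{\widehat E}$ with $\widehat E=E_{\widehat T}(e)$. By \eqref{close}, the vector $\Pi_{T'}\nabla u$ is within $C_{k_0}\alpha^*_{\widehat T}$ of $\bN_{\widehat T}\widehat E$. Hence $|\av{\nabla u}_{T'}|\le C_{k_0}\alpha_{\widehat T}^*$. Also by \eqref{close}, $|E_T(e)-\widehat E|\le C_{k_0}\alpha_{\widehat T}^*$, and therefore $\|r_T^{E_T(e)}-\nabla u\|_T\le C_{k_0}\alpha_{\widehat T}^*$. Choosing first $s$ small and then $k_0$ large, we obtain
\[
\beta_T\le\tfrac12\beta_{\widehat T}+C_{k_0}(\alpha_T^*+\alpha_{\widehat T}^*).
\]
If $T$ or $\widehat T$ is not good this holds trivially, after enlarging the constant. Iteration gives $\beta_T^2\lesssim\sum_{j\ge0}2^{-j}(\alpha_{T_j}^*)^2$, where $T_0=T$ and $T_{j+1}=\widehat{T_j}$. For fixed $j$, the family $(\alpha^*_{T_j})_T$ has Carleson constant at most $C(1+j)$. Hence $\delta_T=\alpha_T^*+\beta_T$ is Carleson.

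\smallskip
\emph{Step 4: the matrices $\bB_T$.}
Use \eqref{span} with $E=E_T(e)$, together with \eqref{Dir}. If $k_0$ is large, which we now fix, and $\delta_T\le\epsilon_1$ for a small $\epsilon_1\le\epsilon_0$, we obtain $\widetilde\bB_Te\cdot e\gtrsim\av w_T$. Reflection in $t$ about $z_T$ preserves the equation and $\phi_T$, so $\widetilde\bB_T$ is block diagonal. Taking $u=t$ in \eqref{beta} shows that its $(0,0)$ entry is $\av w_T(1+O(\beta_T))$.

If $\delta_T\le\epsilon_1$, let $\bB_T$ be $\widetilde\bB_T$ with this entry replaced by $\av w_T$. Otherwise let $\bB_T=\av w_TI$. Then $\bB_T=\av w_T\diag(1,\bar A_T)$ with $\bar A_T$ bounded and uniformly elliptic. For solutions $u$ in $Q_T$ and children $T'$ of $T$,
\begin{equation}\label{BT}
\big|\av{(\bA-\bB_T)\nabla u}_T\big|\lesssim\delta_T\av w_T^{1/2}\|\nabla u\|_T,\qquad
|\bB_{T'}-\bB_T|\lesssim(\delta_T+\delta_{T'})\av w_T .
\end{equation}

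\smallskip
\emph{Step 5: conclusion.}
Sum over the nodes of $\R^n$ with $\ell_T\le C\ell(Q)$ and $z_T\in CQ$, for a large dimensional constant $C$, and define
\[
\gamma_Q^2=\sum_T\frac{\ell_T}{\ell(Q)}\,\frac{w(Q_T)}{w(Q)}\,\delta_T^2 .
\]
This family is Carleson by Fubini's theorem. Let $\bB=\sum\eta_T\bB_T$, where $(\eta_T)$ is a smooth Whitney partition of unity on $\R_+^{n+1}$ and $\eta_T$ is supported where $|x-z_T|\lesssim t\approx\ell_T$. Adjacent nodes of the same step have a common child. So \eqref{BT} gives $(a)$. It also gives $|\bB_T-\bB(X)|\lesssim\gamma_Qb(X)$ for the nodes near $X$ with $\ell_T\approx t$.

For $(b)$, normalize $t\approx1$ and $b(X)=1$. Fix a dyadic $\ell\approx1$ that is small in terms of $n$. Taking differences of successive spline interpolants, write
\[
\psi=\sum_{k\ge0}\ \sum_{\ell_T=2^{-k}\ell}a_T\phi_T,\qquad|a_T|\lesssim2^{-k}\|\nabla\psi\|_\infty ,
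\]
where only nodes with $Q_T\subset B(X,t/2)$ occur. For $Y$ in this ball, let $\delta_j(Y)$ and $w_j(Y)$ be the maxima of $\delta_T$ and $\av w_T$ over the nodes of step $2^{-j}\ell$ with $Y\in Q_T$. Following a chain of parents, we see that if $\ell_T=2^{-k}\ell$ and $Y\in Q_T$, then
\[
|\bB_T-\bB(X)|\lesssim\gamma_Q+\sum_{j\le k}\delta_j(Y)w_j(Y).
\]
Put $D_j^2=\int_{B(X,t/2)}\delta_j^2\,dw$. Because $\av w_T^2\,w^{-1}(Q_T)\lesssim w(Q_T)$, the definition of $\gamma_Q$ gives
\[
\sum_j2^{-j}\widetilde D_j^2\lesssim\gamma_Q^2,\qquad\text{where }\widetilde D_j^2=D_j^2+\int_{B(X,t/2)}\delta_j^2w_j^2\,w^{-1}dY .
\]
Now \eqref{BT} and the Cauchy--Schwarz inequality bound the left side of $(b)$ by a constant times
\[
\|\nabla\psi\|_\infty\,\sigma_u(X)\sum_{k\ge0}2^{-k}\Big(\gamma_Q+\sum_{j\le k}\widetilde D_j\Big)\lesssim\gamma_Q\,\|\nabla\psi\|_\infty\,\sigma_u(X).\qedhere
\]
\end{proof}

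\subsection{A logarithmic estimate for increasing solutions}
A \emph{tree} in a dyadic cube $Q_0$ is a finite family $\Tr$ of dyadic subcubes of $Q_0$ that contains $Q_0$ and the dyadic parent of each of its other members. For $x\in Q_0$ let $\ell(x)$ be half the side of the smallest cube of $\Tr$ containing $x$. Then
\[
\Omega:=\bigcup_{Q\in\Tr}W_Q=\{(x,t):x\in Q_0,\ \ell(x)<t\le\ell(Q_0)\}.
\]
Let $\Omega^*$ be the set of points of $\R^{n+1}_+$ within hyperbolic distance $C_n$ of $\Omega$, where $C_n$ is a large dimensional constant.

\begin{proposition}\label{prop:log}
Let $u$ be a solution in $\bigcup_{X\in\Omega^*}B(X,3t/4)$, with $v=\partial_tu>0$ there. Suppose that $\sigma_u\le Kv$ on $\Omega^*$. Then
\[
\fint_{Q_0}\log\frac{v(x,\ell(x))}{v(x,\ell(Q_0))}\,dw(x)\ge-C_K ,
\]
where $C_K$ does not depend on $\Tr$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $K$.

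\smallskip
\emph{Step 1: a smooth copy of $u$.}
Let $\ba$ be the symmetric part of $\bB/b$. Let $\varphi\ge0$ be smooth, radial, supported in the unit ball, and of integral $1$. For a small $\varrho>0$ set
\[
U(X)=\int u\big(X+\varrho t\,\ba(X)^{1/2}Z\big)\varphi(Z)\,dZ,\qquad F=\nabla U .
\]
By Caccioppoli's inequality and H\"older continuity, the average of $|\nabla u|$ on $B(X,C\varrho t)$ is at most $C\varrho^{\alpha-1}\sigma_u(X)$. Differentiating under the integral sign shows that $F_0=\partial_tU$ is an average of $v$, plus an error of at most $C\varrho^\alpha Kv(X)$. We fix $\varrho$ small. By Harnack's inequality,
\begin{equation}\label{cone}
F_0\approx v,\qquad t^k|\nabla^kF|\lesssim_kv\quad(k\ge0).
\end{equation}

Fix a point $X_0\in W_Q$ near $\Omega$, and put $W=B(X_0,t_0/100)$. Normalize $t_0=b(X_0)=v(X_0)=1$. We write $O(\gamma_Q)$ for a function all of whose derivatives are bounded on $W$ by constants times $\gamma_Q$. Let $\mathcal L_0=\dv(\ba(X_0)\nabla)$. By Proposition \ref{prop:hom}$(b)$,
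\begin{equation}\label{L0}
|\langle\mathcal L_0u,\psi\rangle|\lesssim\gamma_Q\|\psi\|_{C^2},\qquad\psi\in C_c^\infty(B(X_0,1/4)).
\end{equation}

For a function $\Gamma$, let $\Gamma_s$ be the $L^1$-normalized image of $\Gamma$ under $Z\mapsto s\,\ba(X_0)^{1/2}Z$. Choose the radial $\Gamma\in C_c^\infty$ with $\nabla\Gamma=-Z\varphi$. Then $\partial_s\varphi_s=s\mathcal L_0\Gamma_s$, and so
\[
\partial_s(\varphi_s*u)=s\,\Gamma_s*\mathcal L_0u .
\]
Put $U_0=\varphi_\varrho*u$. From this identity and \eqref{L0} we get
\[
\mathcal L_0U_0=O(\gamma_Q),\qquad\varphi_{\varrho t}*u-U_0=O(\gamma_Q),\qquad|\langle u-U_0,\psi\rangle|\lesssim\gamma_Q\|\psi\|_{C^2}
\]
for $\psi\in C_c^\infty(W)$. Since $\ba-\ba(X_0)=O(\gamma_Q)$, it follows that $U-U_0=O(\gamma_Q)$. Therefore
\begin{equation}\label{almost}
\mathcal L_0U=O(\gamma_Q),\qquad\tr(\ba\nabla^2U)=O(\gamma_Q).
\end{equation}
Proposition \ref{prop:hom}, applied to $u$ and to the solution $t$, also gives
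\begin{equation}\label{weak}
\Big|\int\psi\,(\bA\nabla u-\bB F)\,dX\Big|+\Big|\int\psi\,(w-b)\,dX\Big|\lesssim\gamma_Q\|\psi\|_{C^3},\qquad\psi\in C_c^\infty(W).
\end{equation}

We now drop the normalization. Let $W_Q^*$ be the union of the balls $W$ over $X_0\in W_Q$, and put
\[
H_Q^2=\fint_{W_Q^*}\frac{|t\nabla F|^2}{F_0^2}\,dX\lesssim1 .
\]
Interior estimates for $\mathcal L_0$ and \eqref{almost} give
\begin{equation}\label{higher}
t^k|\nabla^kF|\lesssim_k(H_Q+\gamma_Q)F_0\quad\text{on }W_Q,\qquad k\ge1 .
\end{equation}

\smallskip
\emph{Step 2: error terms.}
Take a smooth $\eta$ with $\one_\Omega\le\eta\le1$ and $t^k|\nabla^k\eta|\lesssim_k1$, supported in $\bigcup_{X\in\Omega}B(X,t/100)$. Let $\Tr^*$ consist of the cubes $Q$ such that $W_Q$ meets $\supp\eta$. Let $\mathcal B$ consist of those $Q\in\Tr^*$ with $W_Q^*\not\subset\Omega$. Then
\begin{equation}\label{pack}
\sum_{Q\in\Tr^*}\gamma_Q^2\,w(Q)+\sum_{Q\in\mathcal B}w(Q)\lesssim w(Q_0).
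\end{equation}
The first sum is controlled by the Carleson condition. For the second, let $S$ run over $Q_0$ and the maximal dyadic subcubes of $Q_0$ not in $\Tr$. Each $Q\in\mathcal B$ is a neighbor, of comparable size, of a cube $Q'\subset S$ lying within $C\ell(Q')$ of $\partial S$, for some such $S$. By \eqref{A2}, these cubes $Q'$ have total measure at most $Cw(S)$. This proves \eqref{pack}.

Put $\mathcal E=\sum_{Q\in\Tr^*}H_Q^2\,w(Q)$, which is finite. We write $\Err$ for any quantity bounded by $C\big(w(Q_0)+w(Q_0)^{1/2}\mathcal E^{1/2}\big)$. Call a smooth function $\chi$ \emph{small} if it is supported in $\supp\eta$ and
\[
t^k|\nabla^k\chi|\lesssim_kH_Q+\gamma_Q+\one_{\mathcal B}(Q)\quad\text{on each }W_Q,\qquad k\ge0 .
\]
Use a Whitney partition of unity, \eqref{weak}, Proposition \ref{prop:hom}$(a)$, \eqref{pack} and the Cauchy--Schwarz inequality. For small $\chi$, they show that each of the integrals
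\begin{equation}\label{rules}
\int(w-b)\chi\,\frac{dX}t,\qquad\int(\bA\nabla u-\bB F)\frac\chi{F_0}\,\frac{dX}t,\qquad\int|\nabla\bB|\,|\chi|\,dX
\end{equation}
is $\Err$.

\smallskip
\emph{Step 3: integration by parts.}
By \eqref{cone}, $F$ takes values in a fixed cone $\{|\xi|\le P\xi_0\}$. Let $\Phi$ be the function given by Lemma \ref{lem:convex}. It satisfies $\Phi(F)=\log v+O(1)$, and its first derivatives are homogeneous of degree $-1$. Write $\Phi_j$ and $\Phi_{jk}$ for its derivatives evaluated at $F$. With summation over repeated indices, we compute in two ways
\[
I=\int\bB\nabla F_j\cdot\nabla(t\eta\Phi_j)\,dX .
\]

First expand the last gradient, using $\bB\xi\cdot e_0=b\,\xi_0$:
\[
I=\int t\eta\,b\,\Phi_{jk}\,\ba\nabla F_j\cdot\nabla F_k\,dX+\int\eta\,b\,\partial_t[\Phi(F)]\,dX+\int t\,\bB\nabla[\Phi(F)]\cdot\nabla\eta\,dX .
\]
By Lemma \ref{lem:convex}, \eqref{almost} and \eqref{pack}, the first term is at least $c\mathcal E-Cw(Q_0)$. The third is $\Err$ by \eqref{pack}. By \eqref{higher}, $t\eta\,\partial_t[\Phi(F)]$ is small. So in the second term we may replace $b$ by $w$, using \eqref{rules}, and then $\eta$ by $\one_\Omega$, using \eqref{pack}. Hence
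\begin{equation}\label{first}
I\ge c\,\mathcal E+\int_\Omega\partial_t[\Phi(F)]\,w\,dX-\Err .
\end{equation}

Next use $\nabla F_j=\partial_jF$ and integrate by parts in $\partial_j$:
\[
I=-\int\bB F\cdot\nabla\zeta\,dX-\int(\partial_j\bB)F\cdot\nabla(t\eta\Phi_j)\,dX,\qquad\zeta=\eta\Phi_0+t\,\partial_j(\eta\Phi_j).
\]
The function $tF_0\nabla\zeta$ is small, and $\int\bA\nabla u\cdot\nabla\zeta\,dX=0$. So the first integral is $\Err$ by \eqref{rules}. In the second we write $\nabla(t\eta\Phi_j)=\eta\Phi_je_0+t\nabla(\eta\Phi_j)$. Since $tF_0\nabla(\eta\Phi_j)$ is small, the latter part contributes $\Err$. Put $\omega_j=\eta F_0\Phi_j$; then $t\nabla\omega_j$ and $t^2\nabla^2\omega_j$ are small. We are left with $-\int\partial_jb\,\omega_j\,dX$. We use \eqref{rules} repeatedly, together with the fact that $w$ does not depend on $t$:
\begin{align*}
I&=\int b\,\partial_j\omega_j\,dX+\Err=\int w\,\partial_j\omega_j\,dX+\Err=-\int t\,w\,\partial_j\partial_t\omega_j\,dX+\Err\\
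&=-\int t\,b\,\partial_j\partial_t\omega_j\,dX+\Err=\int\partial_j(tb)\,\partial_t\omega_j\,dX+\Err\\
&=\int b\,\partial_t\omega_0\,dX+\Err=\int w\,\partial_t\omega_0\,dX+\Err=\Err .
\end{align*}
Inserting this in \eqref{first} and absorbing $\mathcal E$, we obtain $\int_\Omega\partial_t[\Phi(F)]\,w\,dX\le Cw(Q_0)$. Integration in $t$ gives the result.
\end{proof}

\subsection{A Calder\'on--Zygmund decomposition}
Fix $f\in L^1(w)$ and put $O_\mu=\{f^\star>\mu\}$. For a node $T$ of $\R^n$ define
\[
c_T=\int f\phi_T\,dw,\qquad f_T=\frac{c_T}{\int\phi_T\,dw},\qquad\lambda_T=\min_{\overline{2Q_T}}f^\star,
\]
\[
\kappa_T=\sum_{T'\text{ child of }T}\phi_T(z_{T'})\,|c_{T'}|-|c_T|\ge0 .
\]
The number $\kappa_T$ measures the cancellation of $f$ at $T$.

Call $T$ \emph{$\mu$-free} if $\lambda_T\le\mu$. Every parent of a $\mu$-free node is $\mu$-free. Let $\St_\mu$ consist of the nodes that are not $\mu$-free but have a $\mu$-free parent. If $S\in\St_\mu$, every point of $Q_S$ is at distance comparable to $\ell_S$ from $\R^n\setminus O_\mu$. So these cubes lie in $O_\mu$ and have bounded overlap. Moreover $|f_T|\lesssim\mu$ whenever $T$ is $\mu$-free or belongs to $\St_\mu$.

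Let $\phi$ be a compactly supported spline of step $\ell$ with $0\le\phi\le1$. Suppose that every node of step $\ell$ with $\phi(z_T)\ne0$ is $\mu$-free. For $S\in\St_\mu$ with $\ell_S<\ell$, define
\[
\pi_S=\sum_{T\ \mu\text{-free parent of }S}\phi(z_T)\,\phi_T(z_S),
\qquad\text{and set}\qquad
f_\phi=\phi f\,\one_{\R^n\setminus O_\mu}+\sum_S\pi_Sf_S\,\phi_S .
\]

\begin{lemma}\label{lem:CZ}
\begin{enumerate}
\item[$(a)$] $\sum_S\pi_S\phi_S=\phi\one_{O_\mu}$. Hence $|f_\phi|\lesssim\mu\phi$ and $\int f_\phi\,dw=\int\phi f\,dw$.
\item[$(b)$] We have
\[
\int_{\R^n\setminus O_\mu}\phi|f|\,dw+\sum_S\pi_S|c_S|=\sum_{\ell_T=\ell}\phi(z_T)|c_T|+\sum_{T\ \mu\text{-free},\ \ell_T\le\ell}\phi(z_T)\,\kappa_T .
\]
\item[$(c)$] $\beta:=\phi f-f_\phi$ equals $\sum_{j\ge0}\sum_{S\in\St_{2^j\mu}}a_{j,S}$ in $L^1(w)$. Only nodes with $Q_S\subset\supp\phi$ occur. Each $a_{j,S}$ is supported in $\overline{Q_S}$, has $\int a_{j,S}\,dw=0$, and satisfies $|a_{j,S}|\lesssim2^j\mu$.
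\end{enumerate}
\end{lemma}

\begin{proof}
Expand $\phi$ one generation at a time, refining only the free nodes. All parents of a free node are free, so the coefficient of a free node $T$ is always $\phi(z_T)$. Thus, with $\ell_k=2^{-k}\ell$,
\[
\phi=\sum_{T\text{ free},\ \ell_T=\ell_k}\phi(z_T)\phi_T+\sum_{\ell_S\ge\ell_k}\pi_S\phi_S .
\]
At a point of $O_\mu$ the first sum vanishes for large $k$. Outside $O_\mu$ the second sum vanishes. This gives $(a)$.

The same refinement, applied to $\sum_{\ell_T=\ell}\phi(z_T)|c_T|$, adds $\phi(z_T)\kappa_T$ each time a free node $T$ is refined. By Lebesgue differentiation and dominated convergence,
\[
\sum_{T\text{ free},\ \ell_T=\ell_k}\phi(z_T)|c_T|\longrightarrow\int_{\R^n\setminus O_\mu}\phi|f|\,dw .
\]
This gives $(b)$.

For $(c)$, note that $\beta=\sum\pi_Sb_S$, where $b_S=(f-f_S)\phi_S$. If $S$ is not $2\mu$-free, then $S\in\St_{2\mu}$ and we leave $b_S$ as it is. Otherwise we apply the construction to $\phi_S$ at level $2\mu$:
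\[
b_S=(f_{\phi_S}-f_S\phi_S)+\sum_{S'\in\St_{2\mu}}\pi_{S'}b_{S'},\qquad\sum\pi_{S'}\phi_{S'}\le\phi_S .
\]
The first term has integral zero and is at most $C\mu\phi_S$ in absolute value. We iterate this. After $j$ steps the remainder is $\sum_{S\in\St_{2^j\mu}}\varpi_Sb_S$, where $\varpi_S\ge0$ and $\sum\varpi_S\phi_S\le\phi$. In particular $\varpi_S\le1$. The remainder has norm at most $2\int_{O_{2^j\mu}}|f|\,dw$, which tends to zero.
\end{proof}

By $(c)$, bounded overlap and Lemma \ref{lem:R}$(a)$, for $q\le p\le1$ we have
\begin{equation}\label{bad}
\|\beta\|_p^p+\|\Rz\beta\|_p^p\lesssim\sum_{j,S}(2^j\mu)^p\,w(Q_S)\lesssim\int_{O_\mu\cap\supp\phi}(f^\star)^p\,dw .
\end{equation}

Let $\phi^\ell$ be the sum of the hat functions of step $\ell$ centered in $[-\ell,\ell]^n$. Since $w(O_\mu)<\infty$, the lemma applies to $\phi^\ell$ for large $\ell$. Letting $\ell\to\infty$ in $(b)$ and using $(a)$, we obtain
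\begin{equation}\label{gain}
\sum_{\lambda_T\le\mu}\kappa_T\le\int_{\{f^\star\le\mu\}}|f|\,dw+C\mu\,w(O_\mu).
\end{equation}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:mean}}
By density we may assume that $f\not\equiv0$ is Lipschitz with compact support. Choose $g$ with $\nabla g=-(\Rz f+\nabla h)$ on $C_0B$, and set
\[
v(\cdot,t)=P_tf>0,\qquad u(\cdot,t)=g+\int_0^tP_sf\,ds .
\]
Then $\partial_tu=v$ and $\nabla_xu=\nabla g+\Rz(f-P_tf)=-\nabla h-\Rz P_tf$. It follows that $Lu=-\sqrt LP_tf=\partial_tv$, so $u$ is a solution in $C_0B\times(0,\infty)$. By \eqref{RH}, Lemma \ref{lem:R}$(c)$ and \eqref{Poisson}, whenever $B(x,t)\subset C_0B$ we have
\begin{equation}\label{sigma}
\sigma_u(x,t)\lesssim v(x,t)+\Big(\fint_{B(x,t)}|\nabla g|^qdw\Big)^{\frac1q}.
\end{equation}

For a dyadic cube $Q$ with center $x_Q$, put $v_Q=v(x_Q,\ell(Q))$. Let $Q_0$ be a dyadic cube that contains the center of $B$ and has comparable size. By \eqref{Poisson}, $\fint_Bf\,dw\lesssim v_{Q_0}$. So we may normalize $v_{Q_0}=1$, and we must show that
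\begin{equation}\label{goal}
\int_{C_0B}(f^q+|\nabla g|^q)\,dw\gtrsim w(Q_0).
\end{equation}

Let $C_1$ be a large dimensional constant, and choose $C_0$ so that $C_1Q_0\subset C_0B$. Let $\tau\in(0,1)$ be small and let $N$ be large. Let $\Tr$ consist of the dyadic cubes $Q\subset Q_0$ with $\ell(Q)>2^{-N}\ell(Q_0)$ such that $Q$, and each of its ancestors in $Q_0$, satisfies
\begin{equation}\label{stop}
v_Q>\tau\qquad\text{and}\qquad\fint_{C_1Q}|\nabla g|^qdw\le\tau^q .
\end{equation}
If $Q_0\notin\Tr$, then \eqref{goal} holds with a constant depending on $\tau$. Otherwise $\Tr$ is a tree. By \eqref{sigma} and Harnack's inequality, $\sigma_u\le Kv$ on $\Omega^*$, with $K$ \emph{independent of $\tau$ and $N$}. Proposition \ref{prop:log} gives
\[
\fint_{Q_0}\log v(x,\ell(x))\,dw\ge-C .
\]

By \eqref{Poisson}, we have $v(x,\ell(x))\lesssim1+\M(f\one_{3Q_0})(x)$ on $Q_0$ and $\int_{3Q_0}f\,dw\lesssim w(Q_0)$. The weak type $(1,1)$ bound for $\M$ then gives $\fint_{Q_0}\log^+v(x,\ell(x))\,dw\le C$. Hence the same bound holds for $\log^-v(x,\ell(x))$.

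Consider the maximal dyadic subcubes $S$ of $Q_0$ that are not in $\Tr$. On those with $v_S\le\tau$ we have $v(x,\ell(x))\le C\tau$. So we can fix $\tau$, independently of $N$, such that these cubes cover at most half of the $w$-measure of $Q_0$. At any other point $x\in Q_0$, either the second condition in \eqref{stop} failed or the last generation was reached. That is,
\[
\M(|\nabla g|^q\one_{C_0B})(x)\gtrsim\tau^q\qquad\text{or}\qquad v(x,2^{-N}\ell(Q_0))\gtrsim\tau .
\]
Therefore
\[
w(Q_0)\lesssim\int_{C_0B}|\nabla g|^qdw+\int_{Q_0}v(x,2^{-N}\ell(Q_0))^qdw .
\]
Since $P_tf\to f$ in $L^2(w)$ as $t\to0$, letting $N\to\infty$ proves \eqref{goal}.\qed

\subsection{Proof of Theorem \ref{thm:main}}
Put $F=|f|+|\Rz f|$. We begin with the easy inequality. Apply Lemma \ref{lem:CZ} with $\phi=\phi^\ell$, where $\mu\to0$ and $\ell=\ell(\mu)\to\infty$. Then $(1-\phi)f\to0$ in $L^1(w)$, and $\|f_\phi\|_2^2\lesssim\mu\|f\|_1\to0$. So $\Rz\beta\to\Rz f$ in measure. By \eqref{bad} and Fatou's lemma, $\|F\|_p\lesssim\|f^\star\|_p$ for $q\le p\le1$.

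For the converse we claim that there are $C$ and $c\in(0,1)$ such that, for all $\lambda>0$ and all $K\ge2$,
\begin{equation}\label{dist}
w(O_\lambda)\le C\Big(w\{\M(F^q)>(c\lambda)^q\}+\frac1\lambda\sum_{c\lambda\le\lambda_T\le K\lambda}\kappa_T+\frac1{\lambda^q}\int_{O_{K\lambda}}(f^\star)^qdw\Big).
\end{equation}
It is essential that $C$ and $c$ do not depend on $K$.

\smallskip
\emph{Step 1: the claim implies the theorem.}
Assume that $f\ne0$. Let $(1+q)/2\le p<1$ and $\lambda_0>0$, and put
\[
J_p(\lambda_0)=\int_{\lambda_0}^\infty\lambda^{p-1}w(O_\lambda)\,d\lambda .
\]
This is finite, because $w(O_\lambda)\lesssim\|f\|_1/\lambda$. We integrate \eqref{dist} against $\lambda^{p-1}d\lambda$ over $(\lambda_0,\infty)$. The last term contributes at most
\[
CK^{q-p}\int_{O_{K\lambda_0}}(f^\star)^pdw\le CK^{q-p}J_p(\lambda_0).
\]
We fix $K$ so large that this can be absorbed. By \eqref{gain}, the middle term contributes at most a constant times
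\begin{align*}
\sum_{\lambda_T\ge c\lambda_0}\kappa_T\lambda_T^{p-1}
&\le(1-p)\int_{c\lambda_0}^\infty\lambda^{p-2}\sum_{\lambda_T\le\lambda}\kappa_T\,d\lambda\\
&\le\int|f|\max\{f^\star,c\lambda_0\}^{p-1}dw+C(1-p)J_p(c\lambda_0).
\end{align*}
Thus, with a constant independent of $p$ and $\lambda_0$,
\begin{multline}\label{J}
J_p(\lambda_0)\lesssim\int_{c\lambda_0}^\infty\lambda^{p-1}w\{\M(F^q)>\lambda^q\}\,d\lambda\\
+\int|f|\max\{f^\star,c\lambda_0\}^{p-1}dw+(1-p)J_p(c\lambda_0).
\end{multline}

The operator $\M$ is bounded on $L^{p/q}(w)$, and $|f|\lesssim f^\star$. So the first two terms on the right are at most $C\|F\|_p^p$. We have $J_p(\lambda)=O(\lambda^{p-1})$ as $\lambda\to0$. Hence there are arbitrarily small $\lambda_0$ with $J_p(c\lambda_0)\le c^{-1}J_p(\lambda_0)$. If $p$ is close enough to $1$, we absorb the last term for these $\lambda_0$ and let $\lambda_0\to0$. This gives $\|f^\star\|_p\lesssim\|F\|_p$.

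For $p=1$, assume that $F\in L^1(w)$. Fix $\lambda_0$ and let $p\uparrow1$ in \eqref{J}. The difference $J_p(c\lambda_0)-J_p(\lambda_0)$ stays bounded, so the last term can again be absorbed. By Fatou's lemma and dominated convergence, $J_1(\lambda_0)\lesssim\|F\|_1$. Now let $\lambda_0\to0$.

\smallskip
\emph{Step 2: a local estimate.}
Each $x\in O_\lambda$ lies in a ball $B$, of radius $r$, such that $m_B(f)>\lambda$ and $m_{sB}(f)\le\lambda$ for all $s\ge2$. Indeed, take a ball of nearly maximal radius among those that contain $x$ and satisfy $m_B(f)>\lambda$. Fix such a ball, and let $M\ge4$ be a large constant.

Choose a node $T_0$ with $4MC_0r\le\ell_{T_0}<8MC_0r$ whose center is nearest to that of $B$. Let $\phi$ be the sum of the hat functions of the descendants of $T_0$ after two generations. Then
\[
\one_{MC_0B}\le\phi\le4^n\phi_{T_0},\qquad|\nabla\phi|\lesssim(Mr)^{-1}.
\]
Put $\mu=K\lambda$ and
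\[
G=\sum_{T\ \mu\text{-free},\ \ell_T\le\ell_{T_0}}\phi_{T_0}(z_T)\,\kappa_T,\qquad
Z=\Big(\frac1{w(B)}\int_{O_\mu\cap Q_{T_0}}(f^\star)^qdw\Big)^{\frac1q}.
\]
We shall prove, with a constant independent of $M$ and $K$, that
\begin{equation}\label{local}
\lambda\lesssim\Big(\fint_{C_0B}F^qdw\Big)^{\frac1q}+\frac G{w(B)}+Z+\frac\lambda M .
\end{equation}

If one of the nodes that make up $\phi$ is not $\mu$-free, its cube lies in $O_\mu\cap Q_{T_0}$. Then $Z\gtrsim\lambda$, and \eqref{local} holds. Otherwise Lemma \ref{lem:CZ} applies both to $\phi$ and to $\phi_{T_0}$. Denote the coefficients for $\phi_{T_0}$ by $\pi_S^0$, and set
\[
\Sigma_\pm=\int_{\R^n\setminus O_\mu}\phi_{T_0}f_\pm\,dw+\sum_S\pi^0_S\,(c_S)_\pm .
\]
By parts $(a)$ and $(b)$ of the lemma, $\Sigma_+-\Sigma_-=c_{T_0}$ and $\Sigma_++\Sigma_-=|c_{T_0}|+G$. Replacing $f$ by $-f$ if necessary, we have $\Sigma_-=G/2$. Write $f_\phi=f_0-f_1$, where $f_0$ and $f_1$ are the positive and negative parts of $f_\phi$. Since $\pi_S\le4^n\pi_S^0$, we obtain $\|f_1\|_1\le4^nG$. We now have
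\[
f=f_0-f_1+\beta+(1-\phi)f .
\]

Choose $\psi$ admissible for $B$ with $|\int f\psi\,dw|>\lambda w(B)$. If $Q_S$ meets $B$, then \eqref{A2} gives $\min\{1,\ell_S/r\}^\alpha\lesssim(w(Q_S)/w(B))^{1/q-1}$. By Lemma \ref{lem:CZ}$(c)$ and \eqref{bad},
\[
\Big|\fint_B\beta\psi\,dw\Big|\lesssim\sum_{j,S}2^j\mu\Big(\frac{w(Q_S)}{w(B)}\Big)^{\frac1q}
\le\Big(\sum_{j,S}(2^j\mu)^q\frac{w(Q_S)}{w(B)}\Big)^{\frac1q}\lesssim Z .
\]
Therefore
\begin{equation}\label{lower}
\lambda\lesssim\fint_Bf_0\,dw+\frac G{w(B)}+Z .
\end{equation}

Apply Lemma \ref{lem:R}$(b)$ on $C_0B$, to write $\Rz((1-\phi)f)=\nabla h+e$ there. On $C_0B$ we then have
\[
f_0=f+f_1-\beta,\qquad\Rz f_0+\nabla h=\Rz f+\Rz f_1-\Rz\beta-e .
\]
The function $f_0$ is non-negative and bounded, with compact support, so Theorem \ref{thm:mean} applies to it. We estimate the terms containing $f_1$ by Kolmogorov's inequality, those containing $\beta$ by \eqref{bad}, and $e$ by Lemma \ref{lem:R}$(b)$. This bounds $\fint_Bf_0\,dw$ by the right side of \eqref{local}. Together with \eqref{lower}, it proves \eqref{local}.

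\smallskip
\emph{Step 3: proof of the claim.}
Fix $M$ so large that the last term in \eqref{local} can be absorbed. There is a constant $M'$ with $\overline{2Q_{T_0}}\subset M'B$. A fixed multiple of $\psi$ is admissible for $M'B$. Hence, for a suitable $c>0$, we have $\lambda_T\ge\lambda_{T_0}\ge c\lambda$ for every node $T$ that contributes to $G$. After decreasing $c$, \eqref{local} shows that at least one of the following holds:
\[
B\subset\{\M(F^q)>(c\lambda)^q\};\qquad
\lambda\,w(B)\lesssim\sum_{\substack{Q_T\subset M'B\\ c\lambda\le\lambda_T\le K\lambda}}\kappa_T;\qquad
\lambda^qw(B)\lesssim\int_{O_{K\lambda}\cap M'B}(f^\star)^qdw .
\]
Let $E\subset O_\lambda$ be compact. By Vitali's lemma there are finitely many such balls $B_i$, with the balls $M'B_i$ disjoint, such that $w(E)\lesssim\sum w(B_i)$. Summing over $i$ and taking the supremum over $E$ gives \eqref{dist}.\qed

\subsection{Proof of Theorem \ref{thm:FM}}
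Let $v=\partial_tu$, fix $s>0$, and put $f_s=v(\cdot,s)$. This function is continuous and belongs to $L^1(w)$. The solution $V(x,t)=v(x,s+t)-P_tf_s(x)$ is continuous up to $t=0$ and vanishes there. Extended by zero, $|V|$ is therefore a subsolution in $\R^{n+1}$. Local boundedness gives $|V(x,t)|\lesssim N_0/w(B(x,\rho))$ for every $\rho>0$. Hence $V=0$, that is, $v(\cdot,s+t)=P_tf_s$.

It follows that
\[
\nabla_xu(\cdot,s+t)-\nabla_xu(\cdot,s)=\nabla\int_0^tP_\tau f_s\,d\tau=\Rz f_s-\Rz P_tf_s .
\]
The last identity holds for functions in $L^2(w)$ by the functional calculus. It extends to the locally bounded function $f_s$ by truncation and \eqref{off}.

We now let $t\to\infty$. Then $\Rz P_tf_s\to0$ in measure. This is clear for functions in $L^2(w)$, and it follows in general from the weak type $(1,1)$ bound. Next, \eqref{RH} shows that for every $\rho>0$ there is $t'\approx\rho$ with
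\[
\int_{B(0,\rho)}|\nabla u(\cdot,t')|^2dw\lesssim N_0^2/w(B(0,\rho)).
\]
So $\nabla_xu(\cdot,t')\to0$ in $L^2_{\rm loc}(w)$ along a sequence $t'\to\infty$. We conclude that $\nabla_xu(\cdot,s)=-\Rz f_s$.

Theorem \ref{thm:main} now gives $\|f_s^\star\|_1\lesssim N_0$. Since $\sup_{t>s}|v(\cdot,t)|\lesssim f_s^\star$, monotone convergence shows that $\sup_{t>0}|v(\cdot,t)|\in L^1(w)$. Hence some sequence $f_{s_k}$ with $s_k\to0$ converges weakly in $L^1(w)$ to a function $f$. Then $v(\cdot,t)=P_tf$ and $f^\star\le\liminf f_{s_k}^\star$. Fatou's lemma completes the proof.\qed

\section{Conical square functions and BMO}\label{sec:cons}

Part $(b)$ of Theorem \ref{thm:intro} is the case $w\equiv1$, $p=1$ of Theorem \ref{thm:main}. Part $(a)$ is contained in the next corollary, whose second formula is an $L^1$ form of the Kato estimate.

\begin{corollary}
For $f\in L^2(w)$ and $g\in W^{1,2}(w)$,
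\[
\|\St_{\rm H}^{L_w}f\|_1\approx\|f\|_1+\|\nabla L_w^{-1/2}f\|_1,\qquad
\|\St_{\rm H}^{L_w}\sqrt{L_w}\,g\|_1\approx\|\sqrt{L_w}\,g\|_1+\|\nabla g\|_1 .
\]
\end{corollary}

\begin{proof}
The second formula is the first one with $f=\sqrt Lg$. By Theorem \ref{thm:main}, it suffices to recall why $\|\St_{\rm H}^{L_w}f\|_1\approx\|f\|_{\Hp^1(w)}$.

The square function is bounded on $L^2(w)$ \cite{CMP}, and its kernel satisfies \eqref{G2}. It is therefore a vector-valued Calder\'on--Zygmund operator, and it maps $\Hp^1(w)$ to $L^1(w)$.

Conversely, suppose that $f\in L^2(w)$ and $\St_{\rm H}^{L_w}f\in L^1(w)$. By \cite{DL}, $f$ is a sum of multiples of molecules in the range of $L$, and the absolute values of the coefficients add up to at most $C\|\St_{\rm H}^{L_w}f\|_1$. These molecules have integral zero, because $k_s$ has integral $1$ in $x$. So they are molecules in the sense of \cite{CW}, and they are uniformly bounded in $\Hp^1(w)$.
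\end{proof}

\begin{corollary}
Every $\varphi\in{\rm BMO}(\R^n,dw)$ can be written as $\varphi=\varphi_0+(\nabla L_w^{-1/2})^*\vec\varphi$, with $\|\varphi_0\|_\infty+\|\vec\varphi\|_\infty\lesssim\|\varphi\|_{\rm BMO}$. That is, for every atom $a$,
\[
\int\varphi\,a\,dw=\int\varphi_0\,a\,dw+\int\vec\varphi\cdot\Rz a\,dw .
\]
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, the map $f\mapsto(f,\Rz f)$ embeds $\Hp^1(w)$ isomorphically into $L^1(w;\R^{n+1})$. The function $\varphi$ defines a bounded functional on $\Hp^1(w)$ \cite{CW}. Extend it by the Hahn--Banach theorem.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} does not hold for all complex matrices. There are such operators whose Riesz transform is unbounded on $L^p$ for some $p\in(1,2)$ \cite{HMM}. By interpolation, that Riesz transform does not map $H^1(\R^n)$ to $L^1(\R^n)$. Our proof uses real coefficients through the positivity of $P_t$, so it does not cover complex operators with Gaussian bounds. It also gives no explicit value for $p_0$.
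\end{remark}

\appendix
\section{A convexity lemma}

The following is a form of the Stein--Weiss inequality \cite{SW} adapted to a cone. We write $\xi=(\xi_0,\xi')\in\R\times\R^n$, and $S_j$ denotes the $j$-th row of a matrix $S$.

\begin{lemma}\label{lem:convex}
Let $P\ge1$. There are $\nu$ and $C$, depending only on $n$ and $P$, such that the function
\[
\Phi(\xi)=\log\xi_0+\exp\big(\nu|\xi'|^2/\xi_0^2\big)
\]
has the following property. If $0<|\xi|\le P\xi_0$, and $\ba$ and $S$ are symmetric $(n+1)\times(n+1)$ matrices with $P^{-1}I\le\ba\le PI$, then
\[
\xi_0^2\sum_{j,k}\partial_j\partial_k\Phi(\xi)\,\ba S_j\cdot S_k\ge|S|^2-C\,|\tr(\ba S)|^2 .
\]
\end{lemma}

\begin{proof}
By homogeneity we may take $\xi_0=1$. Put $\Theta=\exp(\nu|\xi'|^2)\ge1$. Given a direction $(y_0,y')$, set $z=y'-y_0\xi'$. The second derivative of $\Phi$ at $\xi$ in this direction equals
\[
-y_0^2+\Theta\big(2\nu|z|^2+(2\nu\,\xi'\cdot z-y_0)^2-y_0^2\big)\ge2\Theta\,(\nu|z|^2-y_0^2).
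\]
We sum this over the columns of $S\ba^{1/2}$. Let $Y$ be the matrix with rows $S_j-\xi_jS_0$. Then the left side of the asserted inequality is at least $\Theta\,(c\nu|Y|^2-C|S|^2)$.

By the symmetry of $S$, we have $S_{0j}=S_{j0}=\xi_jS_{00}+Y_{j0}$. Hence $S=S_{00}\,\xi\otimes\xi+O(|Y|)$, and $\tr(\ba S)=S_{00}\,\ba\xi\cdot\xi+O(|Y|)$. It follows that $|S|\le C(|Y|+|\tr(\ba S)|)$. Choosing $\nu$ large finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKM} S. Armstrong, T. Kuusi, J.-C. Mourrat, \emph{Quantitative stochastic homogenization and large-scale regularity}, Springer, 2019.

\bibitem{AN} A. Ataei, K. Nystr\"om, \emph{On fundamental solutions and Gaussian bounds for degenerate parabolic equations with time-dependent coefficients}, Potential Anal. 62 (2025), 465--483.

\bibitem{Au} P. Auscher, \emph{On necessary and sufficient conditions for $L^p$-estimates of Riesz transforms associated to elliptic operators on $\R^n$ and related estimates}, Mem. Amer. Math. Soc. 186 (2007).

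\bibitem{AHLMT} P. Auscher, S. Hofmann, M. Lacey, A. McIntosh, P. Tchamitchian, \emph{The solution of the Kato square root problem for second order elliptic operators on $\R^n$}, Ann. of Math. 156 (2002), 633--654.

\bibitem{AT} P. Auscher, P. Tchamitchian, \emph{Square root problem for divergence operators and related topics}, Ast\'erisque 249 (1998).

\bibitem{Ba1} K. Baadi, \emph{Degenerate parabolic equations in divergence form: fundamental solution and Gaussian bounds}, preprint, 2025.

\bibitem{Ba2} K. Baadi, \emph{A boundedness result for degenerate parabolic Riesz transforms with rough coefficients}, arXiv:2609.21949.

\bibitem{BR1} G. Brocchi, A. Ros\'en, \emph{The metric for matrix degenerate Kato square root operators}, arXiv:2404.09580.

\bibitem{BR2} G. Brocchi, A. Ros\'en, \emph{Global quadratic estimates for degenerate elliptic operators on cylinders}, arXiv:2607.14902.

\bibitem{CMP} L. Chen, J.M. Martell, C. Prisuelos-Arribas, \emph{Conical square functions for degenerate elliptic operators}, arXiv preprint, 2016.

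\bibitem{CG} M. Christ, D. Geller, \emph{Singular integral characterizations of Hardy spaces on homogeneous groups}, Duke Math. J. 51 (1984).

\bibitem{CW} R. Coifman, G. Weiss, \emph{Extensions of Hardy spaces and their use in analysis}, Bull. Amer. Math. Soc. 83 (1977).

\bibitem{CMR} D. Cruz-Uribe, J.M. Martell, C. Rios, \emph{On the Kato problem and extensions for degenerate elliptic operators}, Anal. PDE 11 (2018).

\bibitem{CR} D. Cruz-Uribe, C. Rios, \emph{The Kato problem for operators with weighted ellipticity}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{DM} G. Dal Maso, L. Modica, \emph{Nonlinear stochastic homogenization and ergodic theory}, J. Reine Angew. Math. 368 (1986).

\bibitem{DL} X.T. Duong, J. Li, \emph{Hardy spaces associated to operators satisfying Davies--Gaffney estimates and bounded holomorphic functional calculus}, J. Funct. Anal. 264 (2013).

\bibitem{DZ} J. Dziuba\'nski, J. Zienkiewicz, \emph{Hardy space $H^1$ associated to Schr\"odinger operator with potential satisfying reverse H\"older inequality}, Rev. Mat. Iberoamericana 15 (1999).

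\bibitem{FKS} E. Fabes, C. Kenig, R. Serapioni, \emph{The local regularity of solutions of degenerate elliptic equations}, Comm. Partial Differential Equations 7 (1982).

\bibitem{FS} C. Fefferman, E.M. Stein, \emph{$H^p$ spaces of several variables}, Acta Math. 129 (1972).

\bibitem{FKP} R. Fefferman, C. Kenig, J. Pipher, \emph{The theory of weights and the Dirichlet problem for elliptic equations}, Ann. of Math. 134 (1991).

\bibitem{GLY} L. Grafakos, L. Liu, D. Yang, \emph{Maximal function characterizations of Hardy spaces on RD-spaces and their applications}, Sci. China Ser. A 51 (2008).

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen, O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.

\bibitem{HM} S. Hofmann, S. Mayboroda, \emph{Hardy and BMO spaces associated to divergence form elliptic operators}, Math. Ann. 344 (2009).

\bibitem{HMM} S. Hofmann, S. Mayboroda, A. McIntosh, \emph{Second order elliptic operators with complex bounded measurable coefficients in $L^p$, Sobolev and Hardy spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

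\bibitem{Is} K. Ishige, \emph{On the behavior of the solutions of degenerate parabolic equations}, Nagoya Math. J. 155 (1999).

\bibitem{Ja} S. Janson, \emph{Characterizations of $H^1$ by singular integral transforms on martingales and $\R^n$}, Math. Scand. 41 (1977).

\bibitem{KP} C. Kenig, J. Pipher, \emph{The Dirichlet problem for elliptic equations with drift terms}, Publ. Mat. 45 (2001).

\bibitem{MS} B. Muckenhoupt, E.M. Stein, \emph{Classical expansions and their relation to conjugate harmonic functions}, Trans. Amer. Math. Soc. 118 (1965).

\bibitem{SW} E.M. Stein, G. Weiss, \emph{On the theory of harmonic functions of several variables I. The theory of $H^p$-spaces}, Acta Math. 103 (1960).

\bibitem{Uc} A. Uchiyama, \emph{A constructive proof of the Fefferman--Stein decomposition of BMO$(\R^n)$}, Acta Math. 148 (1982).

\bibitem{YZ} D. Yang, J. Zhang, \emph{Riesz transform characterizations of Hardy spaces associated to degenerate elliptic operators}, Integral Equations Operator Theory 84 (2016).

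\end{thebibliography}

\end{document}
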